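# Scaling limit of supercritical self-avoiding walk — a naive approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every supercritical fugacity, every non-empty ergodic Gibbs state of self-avoiding walk on the hexagonal lattice is a single path whose scaling limit is a linear image of space-filling SLE₈. No integrability of the walk is used.

## 1. Introduction

Take a simply connected domain in the hexagonal lattice and two points on its boundary. Choose a self-avoiding path $\gamma$ between them with probability proportional to $x^{|\gamma|}$. The behaviour changes at $x_c$, the inverse of the connective constant, which equals $1/\sqrt{2+\sqrt2}$ [DS12]. For $x>x_c$ one gets the dense polymers of the physics literature, whose exponents were predicted by Duplantier and Saleur [DS87]. Smirnov [S06] conjectured that the scaling limit is SLE₈ for every $x>x_c$.

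Rigorous results have concerned density rather than shape. On the square lattice, Whittington and Guttmann [WG90] and Madras [M95] showed that a supercritical walk crossing a square has length of the order of the area. Duminil-Copin, Kozma and Yadin [DKY14], who restate the conjecture, showed that the walk leaves only holes of logarithmic size. Convergence to SLE₈ was proved by Lawler, Schramm and Werner [LSW04] for the Peano curve of the uniform spanning tree. That curve is a Hamiltonian path of the Manhattan lattice, an exactly solvable model [Ka63]. To the best of my knowledge, no convergence theorem was available for the supercritical walk itself, at any $x$.

We prove the whole-plane form of the conjecture, up to a linear map, for all $x>x_c$. Look at the walk from a uniformly chosen point of a large domain, pass to a local limit, and take an ergodic component which is not empty. We show that it consists of one bi-infinite path $\gamma$, and that for some deterministic linear map $A$,

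$$n^{-1/2}A\gamma(\lfloor nt\rfloor)\ \longrightarrow\ \text{space-filling SLE}_8\text{, parametrized by area.}$$

If the component is invariant under rotation by $2\pi/3$, then $A$ is a scalar. The exact statement is in chapter 5.

Two parts of the original conjecture are **not** proved here. We do not treat the walk in a bounded domain on the scale of that domain. Nor do we exclude that the rotational symmetry of the lattice is spontaneously broken, which is why $A$ appears.

### 1.1. About the proof

The approach loosely resembles Kozma's proof [K02] that loop-erased random walk has a scaling limit, from which we take the term "hybrid graph". His idea is localization. The rest of a random curve feels a box only through some boundary data, so the contents of a random set of boxes may be exchanged for something else. This leads him to a random "hybrid graph" on which random walk is still close to Brownian motion, and lets him compare two models without computing the limit of either.

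In [K02] the boundary data are hitting probabilities. For us they are the way in which the walk pairs up its entry and exit points. In a sparse random set of boxes we forget which of two fillings the walk uses, the two differing by one reconnection. We then replace each such box by an edge, and each region between the boxes by a vertex. The requirement that there be only one curve now says that the edges in use form a spanning tree.

So, given this hybrid graph, the self-avoiding walk is the Peano curve of a weighted uniform spanning tree. Unlike in [K02], the replacement is exact, and no interpolation errors need to be summed. The law of the graph is complicated, but we need only two facts about it: it is ergodic, and its cells are small. An invariance principle of Gwynne, Miller and Sheffield [GMS22] and a theorem of Yadin and Yehudayoff [YY11] then identify the limit.

Some ideas are borrowed from other work. Adding variables to make a model conditionally solvable goes back at least to Edwards and Sokal [ES88]. Biskup and Spohn [BS11] combined it with homogenization, for gradient fields. Filling a hole with a heavy piece of walk, as in lemma 8, is the idea of [DKY14].

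### 1.2. Reading recommendations

Chapter 2 defines Gibbs states and lists the results we quote. Chapter 3 constructs the hybrid graph and shows that its cells are small. On a first reading, take the definition and lemma 12 from it and go on to the main lemma in chapter 4. The rest is a passage to the limit, first for trees and then for curves.

## 2. Generalities

### 2.1. Notations

Fix $x>x_c$. The letters $C$ and $c$ denote positive constants, which may depend on $x$ and change from place to place.

Let $\mathbb T$ be the triangular lattice. Its vertices, called *sites*, are the faces of the hexagonal lattice. A *colouring* $\sigma$ paints each site black or white, and a *cluster* is a connected component of one colour. The *interface* is the set of hexagonal edges separating different colours. It is a disjoint union of loops and bi-infinite paths. A self-avoiding walk crossing a domain is the interface of the colouring which is black on its left.

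The *type* of a site is the number of colour changes around its six neighbours, so it is 0, 2, 4 or 6. These changes divide the neighbours into *arcs*. Recolouring a site of type 2 only pushes the interface across one hexagon, and we call this a *harmless move*. Recolouring a site of type 4 reconnects two pieces of interface.

Let $\Lambda_r(z)$ be the ball of radius $r$ about $z$ in the graph metric of $\mathbb T$. Its *ring* is the cycle of sites at distance $r+1$. Given a colouring $\tau$ of the ring, a *filling* $\alpha$ is a colouring of the ball. We write $|\alpha|$ for the number of pairs of neighbours of different colours with at least one site in the ball.

Inside the ring, the interface consists of *strands*, which join in pairs the points where $\tau$ changes colour, and possibly of loops. If there are no loops, that is, if every cluster meets the ring, we call $\alpha$ *loopless* and denote its pairing by $p(\alpha)$. Harmless moves preserve looplessness and the pairing.

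Let $q$ be a non-crossing pairing of the same points, drawn outside the ring. Let $P^{\tau,q}$ be the probability measure proportional to $x^{|\alpha|}$ on the loopless fillings for which $p(\alpha)$ and $q$ together form one cycle. We consider only those $q$ for which such fillings exist. For constant $\tau$, the measure is concentrated on the constant filling.

**Definition.** A law on colourings is a *Gibbs state* if, for every ball, the conditional law of the filling given the colours outside the ball is a mixture of the measures $P^{\tau,q}$. A *dense state* is a translation-invariant ergodic Gibbs state which is not concentrated on a constant colouring.

The following is immediate from the definition.

**Lemma 1.** *A Gibbs state has almost surely no finite clusters. Given the colours outside a ball and the pairing inside it, the filling has law proportional to $x^{|\alpha|}$ on the loopless fillings with this pairing.*

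A *network* is a connected, locally finite plane graph with polygonal edges and positive conductances $c(e)$. In a finite network, the uniform spanning tree (UST) gives each spanning tree a weight $\prod c(e)$. Curves are compared in the uniform metric modulo increasing reparametrization, unless we say otherwise.

### 2.2. Auxiliary results

**Lemma 2.** *If the ring of $\Lambda_r$ has exactly two colour changes and $r$ is large, the loopless fillings have total weight at least $e^{cr^2}$.*

*Proof* (compare [WG90, M95]). These fillings are the self-avoiding walks between two given boundary edges. Draw the hexagonal lattice so that it has horizontal edges. A *bridge* is a self-avoiding walk between midpoints of horizontal edges which stays between the vertical lines through its ends.

Bridges have the same exponential growth rate $1/x_c$ as all walks ([HW62]; for this lattice see [DS12]). There are only polynomially many possible displacements. So for some $n$, the $n$-step bridges with some fixed displacement have total weight greater than 1. Follow each of them by the mirror image of another. This gives a family of bridges with a common length, a common horizontal displacement, and total weight $a>1$.

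Concatenate $cr$ of these to form a row, and stack $cr$ disjoint rows in $\Lambda_{r/2}$. Join the rows alternately at their right and left ends, and join the two free ends to the given boundary edges. These connections take $O(r)$ steps, so the total weight is at least $a^{cr^2}C^{-r}$. ∎

**Lemma 3.** *Take the self-avoiding walk between two boundary edges of $\Lambda_r$, translate it by a uniformly chosen site of $\Lambda_r$, and let $r\to\infty$. Every subsequential limit is a mixture of dense states and constant colourings, in which the dense states have positive weight. In particular, dense states exist.*

*Proof.* Close the walk by an arc outside $\Lambda_r$. For a ball well inside $\Lambda_r$, the part of this loop outside the ring defines a pairing $q$, and the conditional law of the filling is $P^{\tau,q}$.

The Gibbs property says that the vectors
$$\big(\mathbb P(\text{filling}=\alpha,\ \text{ring}=\tau,\ E)\big)_\alpha$$
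lie in a fixed closed convex cone, for all cylinder events $E$ outside the ball. Hence it passes to the limit, which is translation invariant. The property also survives conditioning on a tail event. Invariant events are tail events up to null sets, so the ergodic components are Gibbs states.

Finally, the walks with at most $\varepsilon r^2$ steps have total weight at most $C(2x)^{\varepsilon r^2}$. For small $\varepsilon$ this is negligible by lemma 2, so the limit has a positive density of interface. ∎

The next four lemmas are quoted from the literature.

**Lemma 4** ([LP16, chapters 4 and 10]).

1. *The UST of a finite network is generated by Wilson's algorithm: starting from a root, add successive loop-erased random walks, each stopped on hitting the tree built so far.*
2. *The probability that the UST contains a given set of edges does not increase when vertices are identified. It does not decrease when other edges are deleted, leaving the graph connected.*
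3. *In an infinite recurrent network, the free and wired USTs of an exhaustion have the same limit. This limit, called the UST, is a spanning tree. If the dual network, with conductances $1/c(e)$, is also locally finite and recurrent, then the duals of the absent edges form its UST.*

**Lemma 5** (Gwynne, Miller and Sheffield [GMS22]). *Let $G$ be a random network with bounded faces, invariant and ergodic under the translations of $\mathbb T$, with conductances in $[1/C,C]$. Let $\rho$ be the radius of the smallest disc about $0$ containing every face that touches a face meeting the unit disc. Suppose that $\rho$ and the number of edges meeting this disc have finite moments of all orders.*

*Then there is a deterministic invertible linear map $A$ such that, for almost every $G$, the random walk on $\delta AG$ from a fixed vertex converges to standard Brownian motion as $\delta\to0$.*

This is a special case of their invariance principle for embedded lattices. A uniform shift makes $G$ stationary in the plane, and our moment assumption implies their finite specific energy condition. Loops and multiple edges may be removed by subdividing.

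**Lemma 6** (Yadin and Yehudayoff [YY11, theorem 1.1]). *Let $G_n$ be finite networks in the closed unit disc, with edge diameters tending to $0$. Suppose that the random walk from a vertex $o_n\to0$, stopped on the unit circle, converges to Brownian motion stopped there. Then its loop erasure, reversed, converges to radial SLE₂ started from a uniform point.*

They reverse before erasing, which gives the same law. They also use rescalings $\delta_nG$ of a single graph with straight edges, and our form reduces to that one as follows. Subdivide the edges, and perturb $G_n$ so that $0$ lies in a face next to $o_n$. Blow the graphs up so fast that each one fits into this face of the next, very near $0$. Join a boundary vertex of each to the next $o_n$ by a short path. At scale $n$, the earlier graphs then form a pendant piece of vanishing diameter, which affects neither limit.

Given distinct points $z_1,\dots,z_k$ in a disc $D$, one can run Wilson's algorithm in the continuum. The $j$th branch is a radial SLE₂ to $z_j$ in the complement of the earlier branches, started from harmonic measure.

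**Lemma 7** ([S00, LSW04], and [HS18] for the whole plane). *These branches almost surely form an embedded forest in which the $z_j$ are leaves. As $D\uparrow\mathbb C$, the probability that they form one tree tends to $1$, and the subtree spanned by the $z_j$ converges in law. The limit $\mathcal T(z_1,\dots,z_k)$ is a subtree of the continuum UST.*

*The Peano curve $\eta:\mathbb R\to\mathbb C$ of the continuum UST is whole-plane space-filling SLE₈, and has the following properties.*

1. *It is continuous and parametrized by area, with $\eta(0)=0$ and $\eta(t)\to\infty$ as $t\to\pm\infty$. Each fixed point is almost surely visited exactly once.*
2. *For fixed $z_j$, almost surely the loop $\eta\cup\{\infty\}$ visits them in the cyclic order of the leaves of $\mathcal T(z_1,\dots,z_k)$. The tree path between two of them is contained in each of the two arcs of the loop between them.*

## 3. The hybrid graph

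From now on $\sigma$ is a sample of a fixed dense state. A large integer $L$ will be chosen in lemma 8, and we put $M=2L+5$.

Call two loopless fillings of a ball *adjacent* if their pairings differ in exactly two pairs. The common pairs do not separate the four endpoints involved. Hence the two exceptional strands border a common region, which is white in one filling and black in the other. Call the first filling *closed* and the second *open*.

In the closed filling, draw a *chord* across this white region, from one exceptional strand to the other. Thickening the chord into a black band gives the open filling, up to a homeomorphism fixing the ring.

**Definition.** Independently of $\sigma$ and of one another, give each site $z$ a mark with probability $1/2$, and a uniformly random colouring $\beta_z$ of $\Lambda_M(z)$, its *proposal*. The ball $\Lambda_M(z)$ is a **switch** if

- $z$ is the only marked site in $\Lambda_{10M}(z)$, and
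- $\beta_z$ is adjacent to the filling given by $\sigma$.

The *state* of a switch, open or closed, is that of the filling given by $\sigma$. The *environment* $\mathcal E$ consists of all the data except the states. Thus at a switch it records the two fillings, but not which of them is the proposal.

Let $\sigma^{\rm cl}$ and $\sigma^{\rm op}$ be the colourings with all switches closed and all switches open. The **hybrid graph** $G$ has a vertex for each black cluster of $\sigma^{\rm cl}$. It has an edge $e$ for each switch, joining the clusters at the two ends of the chord, with conductance
$$c(e)=x^{|\text{open filling}|-|\text{closed filling}|}.$$
A *cell* is a black cluster of $\sigma^{\rm cl}$ or a white cluster of $\sigma^{\rm op}$.

Note that $G$ is a function of $\mathcal E$. Note also that closing switches creates no black connection, and destroys no white connection, between sites outside the switches.

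### 3.1. Global estimates

Consider the coarse triangular lattice $L\mathbb T$. A coarse site $z$ is *bad* if $\sigma$ is constant on $\Lambda_L(z)$, and *good* otherwise. It is *exposed* if it is bad and has a good coarse neighbour.

**Lemma 8.** *If $L$ is large enough, the probability that a given coarse site belongs to a connected bad set of diameter at least $m$ is at most $Ce^{-cm}$.*

**Sublemma 8.1.** *Given the colours outside $\Lambda_{2L}(z)$, the probability that $z$ is exposed is at most $\varepsilon(L)$, where $\varepsilon(L)\to0$.*

*Subproof.* Condition also on the pairing, and let $\alpha$ be a filling in which $z$ is exposed. Say $\Lambda_L(z)$ is black. The nearest white site is at some distance $d\in(L,2L]$ from $z$.

There is a site $s$ of type 2 at distance $d-1$. Indeed, the sites at this distance form a hexagon. Each of them other than a corner has just two outer neighbours, and these are adjacent, so any such site with a white neighbour will do. If there is none, then every white site at distance $d$ is a corner, and we take the corner next to one of them.

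Fix a geodesic from $s$ to $z$ and whiten its sites in order. All these moves are harmless. The ring of $\Lambda_{L-1}(z)$ now contains exactly one white site, so we may refill that ball in any loopless way without changing the pairing of $\Lambda_{2L}(z)$.

By lemma 2, the fillings obtained from $\alpha$ have total weight at least $C^{-L}e^{cL^2}x^{|\alpha|}$. Each of them arises from at most $CL^2$ fillings $\alpha$, because $s$ and the original colour of $z$ let us undo the operation. By lemma 1 we may take $\varepsilon(L)=CL^2C^Le^{-cL^2}$. ∎

*Proof of lemma 8.* Whether $z$ is exposed depends only on $\Lambda_{2L}(z)$. A self-avoiding path of $m$ coarse sites contains $cm$ sites at mutual distance greater than $5L$, with $c$ independent of $L$. So all its sites are exposed with probability at most $\varepsilon(L)^{cm}$. Fix $L$ so large that an exposed path of length $m$ starts at a given site with probability at most $e^{-m}$. In particular, there is almost surely no infinite exposed path.

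Since $\sigma$ is not constant and has no finite clusters, its interface contains an infinite path. The coarse sites nearest to the points of this path form an infinite connected good set.

Let $K$ be the bad component of the given site, and let $U$ be the component of its complement which contains that good set. The sites of $K$ adjacent to $U$ are exposed. They form a connected set, since the coarse lattice is a triangulation. If $K$ were infinite, this set would be infinite too. So $K$ is finite and the set is its outer boundary.

If $K$ has coarse diameter $m$, there is therefore an exposed path of length $m$ starting within coarse distance $m$ of the given site. This has probability at most $Cm^2e^{-m}$, and we sum over $m$. ∎

Let $u$ and $v$ be joined by a black path. We call $\Lambda_{2L}(z)$ a *bottleneck* if it contains a white site and meets every black path from $u$ to $v$.

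**Lemma 9.** *Let $u,v$ be sites at a large distance $R$. The following holds outside an event of probability $Ce^{-c\sqrt R}$. If $u$ and $v$ are joined by a black path, then there are $c\sqrt R$ bottlenecks whose centres are at distance greater than $20M$ from one another and from $u$ and $v$.*

*Proof.* Consider the annuli about $u$ with radii $2j\sqrt R$ and $(2j+1)\sqrt R$, for $1\le j\le\sqrt R/4$. By lemma 8, outside an event of the stated probability, none of them is crossed by a bad path. Each then contains a circuit $z_1,\dots,z_k$ of good coarse sites, separating $u$ from $v$. It is enough to find a bottleneck centred on this circuit.

Choose white sites $y_i\in\Lambda_L(z_i)$. Let $g_i$ be the path from $y_i$ through $z_i$ and $z_{i+1}$ to $y_{i+1}$, made of geodesics, where the same geodesic between $y_i$ and $z_i$ is used in $g_{i-1}$ and $g_i$. Then $g_i\subset\Lambda_{2L}(z_i)$.

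For a black path $\Gamma$ from $u$ to $v$, the intersection number of $\Gamma$ and $g_i$ modulo 2 is well defined, since neither path contains an endpoint of the other. It does not depend on $\Gamma$. Indeed, every white site lies in an infinite white cluster, so no closed black path winds around it.

The sum of these numbers over $i$ is odd, because the circuit separates $u$ from $v$. Hence one of them is odd, and that $g_i$ meets every $\Gamma$. ∎

### 3.2. Local estimates

**Lemma 10.** *Suppose $\sigma$ has no finite clusters, and $\Lambda_{2L}(z)$ is a bottleneck for $u,v\notin\Lambda_{M+1}(z)$. Then $\Lambda_M(z)$ has a filling, adjacent to that of $\sigma$, which disconnects $u$ from $v$.*

*Proof.* Whiten black sites of type 2 in $\Lambda_M(z)$, one at a time, until none is left. These moves are harmless. So there are still no finite clusters, $u$ and $v$ are still connected, and $\Lambda_{2L}(z)$ is still a bottleneck. Moreover,

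$(*)$ a black site of $\Lambda_M(z)$ with four consecutive black neighbours has six black neighbours.

Let $\Gamma$ be a self-avoiding black path from $u$ to $v$. Call a site of $\Gamma$ a *neck* if its predecessor and successor lie in different black arcs.

**Sublemma 10.1.** *There is a neck in $\Lambda_{2L+2}(z)$.*

*Subproof.* Take $f\in\Gamma\cap\Lambda_{2L}(z)$ and suppose it is not a neck. Its two edges in $\Gamma$ then belong to a fan of triangles with black vertices. Let $K$ be the union of all such black triangles which can be reached from this fan across common edges. The path $\Gamma$ cannot leave $K$ without passing a neck in $K$. So it is enough to show that $K$ has diameter at most 2.

The ball $\Lambda_{2L}(z)$ contains both $f$ and a white site. Hence $K$ has a triangle $abc$ with $a\in\Lambda_{2L}(z)$ and with $ab$ on the boundary of $K$. Both $a$ and $b$ have a white neighbour.

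If $K$ has at most two triangles we are done. Otherwise $abc$ belongs to a chain of three triangles of $K$. These share a vertex, which has six black neighbours by $(*)$, and so must be $c$. Thus $K$ contains the hexagon about $c$.

If a vertex of this hexagon has a white neighbour, then by $(*)$ both sides of the hexagon at that vertex lie on the boundary of $K$. The two adjacent vertices then have white neighbours as well. Going around from $a$, we find that $K$ is this hexagon. ∎

We next arrange for a neck of type 4. Let $f$ be the neck just found, and suppose it has type 6. Let $h$ and $g$ be its predecessor and successor. The two common neighbours of $f$ and $g$ are white, so $g$ is a neck too. If $g$ has type 4 we use it.

Otherwise both have type 6. Let $b$ be their common neighbour which is not adjacent to $h$. The colours alternate around $f$ and around $g$, so $b$ has four consecutive black neighbours. It also has a white neighbour, since its cluster is infinite. Thus $b$ has type 2, and blackening it is harmless. After this move $f$ is a neck of type 4.

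Now whiten the neck of type 4. Each of its two black arcs is joined to the ring by $\Gamma$, and the new white site is attached to old ones. So the filling remains loopless.

If $u$ and $v$ were still connected, there would have been a black cycle through the neck separating its two white arcs. That cycle would enclose a finite white cluster, which is impossible. So $u$ and $v$ are disconnected, and in particular the pairing has changed. Only two pieces of interface were reconnected, so exactly two pairs have changed. ∎

**Lemma 11.** *The probability that a given site belongs to a cell of diameter at least $R$ is at most $Ce^{-c\sqrt R}$.*

*Proof.* Let $u,v$ be at distance $R$. Consider the event that they lie outside the switches and are joined by a black path in $\sigma^{\rm cl}$. On this event they are also joined in $\sigma$.

Condition on $\sigma$, outside the exceptional event of lemma 9. At each of the $c\sqrt R$ bottlenecks there is a fixed positive probability that the centre $z$ is the only marked site of $\Lambda_{10M}(z)$, and that $\beta_z$ is the filling of lemma 10. These events are independent. If one occurs, then $\Lambda_M(z)$ is a switch whose closing disconnects $u$ from $v$, and closing the other switches cannot reconnect them. So our event has probability at most $Ce^{-c\sqrt R}$.

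A black cell of large diameter $R$ or more contains two sites outside the switches, one within distance $CM$ of the given site and the other at distance between $R/4$ and $R/2$ from the first. A union bound over $CR^2$ pairs proves the claim for black cells. Exchanging the colours exchanges open and closed, and gives the claim for white cells. ∎

We can now draw $G$. The white clusters of $\sigma^{\rm cl}$ are infinite, so the black cells, as unions of hexagons, are disjoint closed topological discs. Put a vertex in each disc, and extend the chords to these vertices by disjoint polygonal arcs.

The components of the complement of the discs and chords correspond to the white cells, and agree with them outside the switches. Put a dual vertex in each component, and draw the dual graph $G^*$ across the chords. All choices are made by rules which commute with translations.

**Lemma 12.** *Both $G$ and $G^*$ satisfy the hypotheses of lemma 5, and both are almost surely recurrent.*

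*Proof.* By lemma 11, the graphs are locally finite and have bounded faces. A finite component of $G$ would give a finite black cluster of $\sigma$, so there is none. The boundary of a bounded face is therefore connected, and hence so is $G$.

The conductances take finitely many values. Ergodicity holds because the graphs are factors of the product of an ergodic field and an independent i.i.d. field. The moment conditions follow from lemma 11, since there is at most one edge for each site.

For recurrence use the test function $(1-\log_+|z|/\log R)_+$. Its energy is at most
$$\frac{C}{\log^2R}\sum_{|v|\le R}\ \sum_{e\ni v}\frac{(\operatorname{diam}e)^2}{1+|v|^2},$$
whose expectation is at most $C/\log R$. By Fatou's lemma, the effective conductance to infinity vanishes almost surely. ∎

## 4. The proof core

### 4.1. Localization

Let $T$ be the set of open switches. Let $T^*$ be the set of dual edges corresponding to the closed ones.

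**Main lemma.** *Given $\mathcal E$, the set $T$ is the UST of $G$, and $T^*$ is the UST of $G^*$. The interface of $\sigma$ is almost surely a single bi-infinite path.*

*Proof.* **Step 1.** Fix a ball $\Lambda$. Enlarge the probability space by a pairing $q$, so that given $q$ and the colours outside $\Lambda$, the filling has law $P^{\tau,q}$. The marks and proposals remain independent of everything else.

Call a switch *inner* if it lies in $\Lambda$ together with its ring. Condition on $q$, on $\mathcal E$, and on the states of all other switches. Changing the state of an inner switch means interchanging its filling with its proposal, and all proposals are equally likely. Hence the states of the inner switches have conditional probability proportional to
$$\prod_{e\text{ inner and open}}c(e)\ \cdot\ \mathbf 1\{\text{the interface inside the ring and }q\text{ form one loop}\}.\tag{1}$$

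**Step 2.** Close the inner switches, and complete the colouring outside the ring according to $q$, to get a picture on the sphere. Let $H$ be the finite graph whose vertices are the black regions of this picture and whose edges are the inner switches.

Opening switches attaches bands to these regions. There is one loop exactly when the resulting black set is a disc. This happens exactly when all the regions are discs and the bands form a spanning tree of $H$. The first condition does not involve the states, and it holds because the actual configuration has one loop. So (1) is the law of the UST of $H$.

**Step 3.** Let $G_0$ be a finite connected induced subgraph of $G$, and let $F$ be a set of its edges. Once $\Lambda$ is large enough, depending only on $\mathcal E$ and $G_0$, the graph $H$ contains $G_0$, with the same incident edges as in $G$. Apply part 2 of lemma 4, and average over $q$ and the remaining states. We get
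$$\mathbb P^{\rm wired}_{G_0}(F\subset\text{UST})\ \le\ \mathbb P(F\subset T\mid\mathcal E)\ \le\ \mathbb P^{\rm free}_{G_0}(F\subset\text{UST}).$$
Let $G_0$ increase to $G$. By recurrence, the two bounds have the same limit. These probabilities determine the law of $T$, so $T$ is the UST of $G$. Part 3 of lemma 4 gives the claim for $T^*$.

**Step 4.** Both trees are connected, so $\sigma$ has one black cluster and one white cluster. Its interface has no loops, and two bi-infinite paths would cut the plane into three parts. So it is a single path. ∎

We denote this path by $\gamma$. Orient it with black on its left, and let $\gamma(0)$ be a vertex nearest to the origin.

### 4.2. Continuity

We need lemma 6 for several branches and in the whole plane. The argument is familiar (compare [LSW04, BLR20]). We give it to make clear that no estimate on the lattice scale is required.

**Lemma 13.** *Let $G$ be a recurrent network and let $\delta_n\to0$. Suppose that the edges of $\delta_nG$ meeting any bounded set have diameters tending uniformly to $0$. Let $v_1^n,\dots,v_k^n$ be vertices of $\delta_nG$ tending to distinct points $z_1,\dots,z_k$, and suppose that the walk from each converges to Brownian motion.*

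*Then the subtree of the UST spanned by these vertices converges in law to $\mathcal T(z_1,\dots,z_k)$. That is, the paths between pairs converge jointly with the cyclic order of the leaves.*

*Proof.* First take a large disc $D$. Subdivide the edges where they cross its boundary, wire the outside, and run Wilson's algorithm from $v_1^n,\dots,v_k^n$. Suppose inductively that the first $j-1$ branches converge to their continuum counterparts. We may assume that they do so almost surely.

Let $D_n$ be $D$ slit along these branches. Let $\varphi_n$ map $D_n$ conformally onto the unit disc, sending $v_j^n$ to $0$ with positive derivative. The slits converge uniformly to an embedded forest, so the complements of the $D_n$ are uniformly locally connected. Hence $\varphi_n^{-1}$ converges uniformly on the closed disc [P92, chapter 2].

We claim that the image under $\varphi_n$ of the next walk converges to Brownian motion stopped on the circle. Until shortly before the exit time, this is conformal invariance. Immediately after its exit time, the limiting Brownian motion makes small loops around the exit point. The walk follows these loops, so by planarity it is stopped after a further piece of small diameter. By Beurling's estimate, connected subsets of $D_n$ of small diameter have uniformly small images under $\varphi_n$. This proves the claim, and also shows that the images of the edges are small.

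After an arbitrarily small change of the embedding, making the edges polygonal, lemma 6 applies. Mapping back by $\varphi_n^{-1}$ shows that the $j$th branch converges. Its endpoint on the unit circle converges too, and this endpoint determines the place of the new leaf in the cyclic order. The induction is complete.

To remove the wiring, let $t$ be a tree inside $D$ which contains the $v_j^n$ and has no other leaves. By part 2 of lemma 4, the UST of $\delta_nG$ is at least as likely to contain $t$ as the wired one. Sum over $t$. The total variation distance between the two spanned subtrees is then at most the probability that the wired branches do not form one tree inside $D$. By lemma 7, this tends to $0$ when first $n\to\infty$ and then $D\uparrow\mathbb C$. ∎

## 5. The limit process

Let $A$ and $A_*$ be the linear maps which lemma 5 gives for $G$ and $G^*$. We may take them symmetric and positive definite. We shall not need to know whether they are proportional.

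**Lemma 14.** *As $\delta\to0$, the loop $\delta A\gamma\cup\{\infty\}$ converges in law to $\eta\cup\{\infty\}$, as an oriented loop on the Riemann sphere.*

*Proof.* All objects are drawn after applying $\delta A$, and diameters are spherical. By lemma 11 and Borel–Cantelli, the diameters of the cells and switches tend uniformly to $0$. We may therefore replace $\gamma$ by the boundary of the union of the black discs and thin bands around the open chords. The two curves differ by a homeomorphism supported in the switches.

Fix a small $\varepsilon>0$. Call a finite plane tree *fine* if the path between any two cyclically consecutive leaves has diameter less than $\varepsilon$. Let $Q$ consist of $m$ independent uniform points of the sphere. As $m\to\infty$, the times at which $\eta$ visits $Q$ become dense, so by lemma 7 the probability that $\mathcal T(Q)$ is fine tends to 1. The same holds for the subtree spanned by $Q$ in the image of the continuum UST under $AA_*^{-1}$. Fix a deterministic $\varepsilon$-dense set $Q$ for which both probabilities exceed $1-\varepsilon$.

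For $z\in Q$, choose a point $\hat z$ on the boundary of the nearest black disc, away from the chords and their bands. It lies on $\gamma$, and it determines a vertex of $G$ and a vertex of $G^*$.

By stationarity and lemma 5, the conditional laws of the walks from these vertices converge in probability to their Brownian limits. Along subsequences they converge almost surely. So the main lemma and lemma 13 apply to both $T$ and $T^*$, with two consequences.

- The cyclic order of the points $\hat z$ along $\gamma$ converges in law to the order of $Q$ along $\eta$.
- For small $\delta$, with probability at least $1-3\varepsilon$, the subtrees of $T$ and $T^*$ spanned by these vertices are both fine.

Assume the second event, and let $\hat z,\hat w$ be consecutive along $\gamma$. They correspond to consecutive leaves in both subtrees, since $\gamma$ is the common boundary of the black and white regions.

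Join $\hat z$ to $\hat w$ through the black region, following the path in $T$. Return through the white region, following the path in $T^*$. The result is a Jordan curve of diameter at most $3\varepsilon$, which separates the two arcs of $\gamma\cup\{\infty\}$ between $\hat z$ and $\hat w$. One of these arcs therefore lies in a cap of radius $3\varepsilon$. It cannot be the arc which carries all the other marked points.

So every arc of $\gamma$ between consecutive marked points has diameter at most $6\varepsilon$. Hence $\gamma$ is within $C\varepsilon$ of the geodesic polygon which visits $Q$ in the same cyclic order. If $m$ was chosen large enough, the same is true of $\eta$ with probability $1-\varepsilon$. The laws of these polygons converge, and $\varepsilon$ was arbitrary. ∎

**Theorem.** *Let $x>x_c$. Self-avoiding walk on the hexagonal lattice with fugacity $x$ has at least one dense state. In every dense state the interface is almost surely a single bi-infinite path $\gamma$, and there is a deterministic invertible linear map $A$ such that*
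$$\big(n^{-1/2}A\gamma(\lfloor nt\rfloor)\big)_{t\in\mathbb R}\ \longrightarrow\ \big(\eta(t)\big)_{t\in\mathbb R}$$
*in law, uniformly on compact sets of times. Here $\eta$ is whole-plane space-filling SLE₈, parametrized by area. If the state is invariant under rotation by $2\pi/3$, then $A$ may be taken to be a scalar.*

*Proof.* Existence is lemma 3, and the single path is given by the main lemma.

Multiply $A$ by a scalar so that the vertices of $A\gamma$ have density 1 in the plane. Give each vertex of $n^{-1/2}A\gamma$ mass $1/n$. By the ergodic theorem, these measures converge vaguely to Lebesgue measure.

By lemma 14, we may couple the curves and parametrize them by the circle $\mathbb R\cup\{\infty\}$ so that they converge uniformly to $\eta$ on the sphere. Transfer the masses to this circle, obtaining measures $m_n$ which are asymptotically bounded on compact subsets of $\mathbb R$.

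Any vague limit $m$ of these measures on $\mathbb R$ is pushed forward by $\eta$ to Lebesgue measure. Almost every point of the plane has just one preimage, so for every interval $I$,
$$m(I)=\operatorname{area}\eta(I)=|I|.$$
Further, the parameter of $\gamma(0)$ tends to $0$, the only time at which $\eta$ visits the origin. So the time changes which count steps converge locally uniformly to the identity. This proves the convergence.

Finally, suppose the state is invariant under rotation by $2\pi/3$. Then so is the law of $G$, apart from the way it is drawn inside the cells, which does not affect the limit of the walk. The covariance of the limiting Brownian motion is therefore invariant under this rotation, and must be a scalar. ∎

*Remark.* If the dense state is unique up to exchanging the colours, then it is invariant under this rotation, and the limit is SLE₈ itself.

### 5.1. Extensions

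The following are directions for further work, and none of them is proved here.

- The natural next question is uniqueness of the dense state. By the remark, it would remove the linear map. It would also be the starting point for bounded domains, where one must rule out different states occupying different parts of the domain.
- The exact form of the weight $x^{|\gamma|}$ plays a small role. I expect the argument to allow stiffness and other finite-range interactions, whenever the analogue of lemma 2 holds.
- The geometry of the lattice enters mainly in sublemma 8.1 and lemma 10. The square lattice would need new versions of these two local constructions.
- The method says nothing about $x=x_c$. There lemma 2 fails, and there is no reason for the cells of the hybrid graph to be small.
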